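# Asymptotic completeness of the massless spin-boson model at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness for a finite quantum system linearly coupled to a massless Bose field, at positive and at zero temperature, with no smallness assumption and no infrared cutoff. At positive temperature, for irreducible couplings that reach all frequencies and satisfy a decay and a nondegeneracy condition, the interacting system is isomorphic to the free Bose gas. The proof uses Abou Salem's isothermal theorem to erase the state of the small system reversibly. As an intermediate step we prove return to equilibrium at all couplings and all positive temperatures.

## 1. Results

### 1.1 The model

Let $\mathfrak k$ be a separable Hilbert space with a conjugation, for example $L^2(S^2)$. Let $\mathfrak h=L^2(\mathbb R_+,du;\mathfrak k)$, where $u$ is the boson energy. Write $\Phi(f)=a(f)+a^*(f)$, $W(f)=e^{i\Phi(f)}$ and $f_t=e^{-itu}f$, and let $N$ be the number operator. The Hamiltonian on $\mathbb C^d\otimes\Gamma(\mathfrak h)$ is
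$$H=H_S+d\Gamma(u)+\sum_{j=1}^m G_j\Phi(g_j).$$
Here $H_S,G_j\in M_d$ are Hermitian matrices, and we always assume $u^{-1/2}g_j,\ ug_j\in\mathfrak h$.

We use the glued representation of Jakšić and Pillet [JP1]. For $0<\beta\le\infty$ put $n(u)=(e^{\beta u}-1)^{-1}$. For $f\in\mathfrak d=\{f\in\mathfrak h:u^{-1/2}f\in\mathfrak h\}$ define $f^\beta\in\mathcal K=L^2(\mathbb R;\mathfrak k)$ by
$$f^\beta(u)=\sqrt{1+n(u)}\,f(u),\qquad f^\beta(-u)=\sqrt{n(u)}\,\overline{f(u)}\qquad(u>0).$$
Let $\mathcal F=\Gamma(\mathcal K)$, with vacuum $\Omega_f$ and $L_f=d\Gamma(u)$. On $\mathcal H=\mathcal E\otimes\mathcal F$ define
$$L=L_S+L_f+\sum_\alpha Q_\alpha\Phi(\gamma_\alpha)$$
with the following data.

* If $\beta=\infty$, then $\mathcal E=\mathbb C^d$, $L_S=H_S$, and the pairs $(Q_\alpha,\gamma_\alpha)$ are the $(G_j,g_j^\infty)$. Thus $L$ is $H$ plus an uncoupled field of negative energies.
* If $\beta<\infty$, then $\mathcal E=M_d$ with the Hilbert–Schmidt product. A matrix $X$ acts by left multiplication, and $X'$ is right multiplication by $X^*$. We set $L_S=H_S-H_S'$. The pairs are $(G_j,g_j^\beta)$ and $(-G_j',e^{-\beta u/2}g_j^\beta)$. This is the standard Liouvillean.

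For $\beta<\infty$ put $w(f)=W(f^\beta)$, $M_f=\{w(f):f\in\mathfrak d\}''$ and $M=M_d\otimes M_f$. We use the following standard facts, which hold at any coupling [AW, DJP, DJ].

* $M_f$ is a factor, and $\Omega_f$ is cyclic and separating for it, with modular operator $e^{-\beta L_f}$. The state $\omega_f$ of $\Omega_f$ is mixing for $\tau_f^t=\operatorname{Ad}e^{itL_f}$.
* $L$ is essentially self-adjoint, and $\tau^t=\operatorname{Ad}e^{itL}$ preserves $M$.
* $M$ has a cyclic and separating unit vector $\Omega$ with modular operator $\Delta=e^{-\beta L}$. Its modular conjugation is $J(X\otimes\xi)=X^*\otimes\Gamma(\mathsf j)\xi$, where $(\mathsf jF)(u)=\overline{F(-u)}$. Its state $\omega$ is the interacting KMS state.

### 1.2 Hypotheses and theorems

**(I)** Only scalar matrices commute with $H_S,G_1,\dots,G_m$.

**(W)** The spectral density matrix $\Lambda(u)=(\langle g_j(u),g_l(u)\rangle)_{j,l}$ is continuous and invertible on $(0,\infty)$.

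**(E)** Some real combination $c\cdot G=\sum_j c_jG_j$ has a simple lowest eigenvalue.

For a real measurable function $\theta$, define the position representation of $\mathcal K$ by $F(x)=(2\pi)^{-1/2}\int e^{iux+i\theta(u)}F(u)\,du$. In it, $F_t(x)=F(x-t)$. Put $[F]=\sum_\alpha\int_{\mathbb R}|\langle F_r,\gamma_\alpha\rangle|\,dr$.

**(D$_\pm$)** For some $\theta$ and all $\alpha$,
$$\int_0^\infty\big(\|1_{|x|>y}\gamma_\alpha\|+[1_{\pm x>y}\gamma_\alpha]\big)\,dy<\infty .$$

This implies $\gamma_\alpha\in L^1(dx)$, by Cauchy–Schwarz on dyadic intervals. Hence $[F]\le C\|F\|_{L^1(dx)}$. All four hypotheses are unchanged when the $g_j$ are multiplied by a nonzero coupling constant.

**Theorem 1 (completeness at positive temperature).** *Let $\beta<\infty$ and assume (I), (W), (E), (D$_\pm$). The Møller morphism*
$$\mu_\pm(A)=\operatorname*{s-lim}_{t\to\pm\infty}\tau^t\tau_f^{-t}(A)$$
*is an isomorphism of $(M_f,\tau_f,\omega_f)$ onto $(M,\tau,\omega)$. Thus $A\Omega_f\mapsto\mu_\pm(A)\Omega$ extends to a unitary $\mathcal F\to\mathcal H$ intertwining $L_f$ and $L$.*

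**Theorem 2 (return to equilibrium).** *Let $\beta<\infty$ and assume (I), (W). Then $\ker L=\mathbb C\Omega$, and $L$ is purely absolutely continuous on $\Omega^\perp$. Hence $\varphi(\tau^t(A))\to\omega(A)$ as $|t|\to\infty$, for every normal state $\varphi$ and every $A\in M$.*

**Theorem 3 (completeness at zero temperature).** *Let $\beta=\infty$ and assume only (D$_\pm$). Define the wave operator, for eigenvectors $\phi$ of $H$, by*
$$\mathcal W_\pm(\phi\otimes W(f)\Omega_f)=\lim_{t\to\pm\infty}e^{itH}W(f_t)e^{-itH}\phi .$$
*It is unitary from $\mathcal H_{\rm pp}(H)\otimes\Gamma(\mathfrak h)$ onto $\mathbb C^d\otimes\Gamma(\mathfrak h)$.*

**Proposition 4.** *Both (D$_+$) and (D$_-$) hold in each of the following cases.*

(a) *For some $\theta$ and some $s>3/2$, all $e^{i\theta}\gamma_\alpha$ lie in the Sobolev space $H^s(\mathbb R,du;\mathfrak k)$.*

(b) *The $g_j$ are $C^3$ on $(0,\infty)$. For $0\le k\le3$, $\partial^kg_j$ decays rapidly at infinity and is $O(u^{p/2-k})$ at zero, where $p>1$ if $\beta=\infty$ and $p>2$ if $\beta<\infty$.*

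(c) *$\beta<\infty$, $m=1$, $\mathfrak k=\mathbb C$ and $g(u)=\lambda u^{1/2}e^{-\ell u}$ with $\lambda\in\mathbb R$, $\ell>0$.*

For example, take the usual spin-boson model: $G=\sigma_z$, any $H_S$ with nonzero tunnelling, and spectral density $\lambda^2u^pe^{-u/u_c}$. For every $\lambda\ne0$, Theorem 1 applies when $p=1$ (the Ohmic case) or $p>2$, Theorem 2 when $p>0$, and Theorem 3 when $p>1$.

### 1.3 Previous results and what is new

Møller [Mø, subsection "(Open) Problems I"] poses the problems of asymptotic completeness at zero temperature, of asymptotic completeness at positive temperature, and of ergodicity and mixing, for these systems at full coupling. Theorems 1–3 answer them under the hypotheses above.

*Zero temperature.* The problem goes back at least to Hübner and Spohn [HS]. Completeness was known for massive bosons [DG], with an infrared cutoff [FGS], and for small perturbations of a harmonic oscillator [S]. Gérard [G] obtained partial results for massless bosons. For the massless spin-boson model the best results were those of De Roeck, Griesemer and Kupiainen [DGK] and of Faupin and Sigal [FS]. They rest on the uniform photon bound of [DK], which requires weak coupling and the Fermi golden rule condition. Theorem 3 removes both requirements, and Proposition 4(b) covers all form factors of [DGK].

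*Positive temperature.* Scattering theory in this setting was initiated by Robinson [R]. The completeness proofs known to me treat small perturbations of quasi-free systems; see [MB] and its references. I know of no earlier proof of Theorem 1 for the spin-boson model, even at weak coupling.

Return to equilibrium was known at weak coupling [JP1, BFS, DJ, FM]. Ergodicity was known at arbitrary coupling if the tunnelling is small [KMS]. Theorem 2 has no small parameter. Hypothesis (I) is necessary for it. Hypothesis (W) asks for coupling at all frequencies, whereas the weak-coupling theorems need it only at the Bohr frequencies. An analogous condition appears in the classical theory [JP2]. We obtain no convergence rates.

*Method.* The isothermal theorem of Abou Salem [A, Theorem 7.3], obtained with Fröhlich [AF] and based on the gapless adiabatic theorem [AE], says that a slowly driven system follows its instantaneous KMS vector in norm. We apply it to a cycle that raises and then lowers a large bias. This is an erasure process, as in [JP3]. Because the cycle is reversible, it cannot turn a vector orthogonal to the scattering states into a scattering state. Because it erases, it turns every vector into a scattering state, up to a small error. Together these facts give completeness.

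A related link between synchronization and completeness is known for Markov chains [KM]. At zero temperature we use the glued space as in [G], and local compactness as in [DGK].

We treat the sign $+$. The other case follows by reversing $t$ and $x$ in the proofs.

## 2. Outgoing radiation decouples

For $\beta<\infty$ and a Schwartz function $h:\mathbb R\to\mathbb R^m$, let $U(t,s)$ be the propagator of $L+h(t)\cdot(G-G')$. For $\beta=\infty$ let $U(t,s)=e^{-i(t-s)L}$.

All propagators below are given by Dyson series in the interaction picture of $L_f$. These converge on $\mathcal D=\bigcap_rD(e^{rN})$ and preserve it, because fields are $N^{1/2}$-bounded and $(N+k)!/N!\le k!\,2^{N+k}$. Weyl operators also preserve $\mathcal D$. This justifies the Heisenberg and Duhamel formulas that we use on $\mathcal D$.

Define $\mathsf a:D(N^{1/2})\to\mathcal K\otimes\mathcal H$ by $(\langle F|\otimes1)\mathsf a=a(F)$. Then $\|(p\otimes1)\mathsf a\psi\|^2=\langle\psi,d\Gamma(p^*p)\psi\rangle$. For $\psi\in\mathcal D$ the Heisenberg equation reads
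$$\mathsf aU(t,s)\psi=\big(e^{-i(t-s)u}\otimes U(t,s)\big)\mathsf a\psi-i\sum_\alpha\int_s^t(\gamma_\alpha)_{t-r}\otimes U(t,r)Q_\alpha U(r,s)\psi\,dr.\tag{1}$$
Since $\|\Phi(F)\phi\|\le2\|a(F)\phi\|+\|F\|\|\phi\|$, it follows that
$$\|\Phi(F)U(t,s)\psi\|\le C\big(\|F\|+[F]\big)\|(N+1)^{1/2}\psi\|,\tag{2}$$
with $C$ independent of $h,t,s$.

Assume (D$_+$) for the rest of this section. Cutting space at $x=R$ gives $\mathcal H=\mathcal H_{<R}\otimes\mathcal F_{>R}$, with $\mathcal E$ included in the first factor. For $Y\in B(\mathcal F_{>R})$ put
$$Y_T=e^{-iTL_f}Ye^{iTL_f}\in B(\mathcal F_{>R+T}).$$
Let $U^R(T)$ be the propagator from time $0$ to time $T$ obtained by replacing $\gamma_\alpha$, at time $r$, with $1_{x<R+r}\gamma_\alpha$. In the interaction picture this form factor is $1_{x<R}\gamma_\alpha(\cdot+r)$. Therefore
$$e^{iTL_f}U^R(T)\in B(\mathcal H_{<R}),\qquad U^R(T)Y=Y_TU^R(T).\tag{3}$$

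**Lemma 5.** *For each $\psi\in\mathcal H$,*
$$\vartheta_R(\psi):=\sup_{h}\sup_{t,T\ge0}\big\|\big(U(T,0)-U^R(T)\big)U(0,-t)\psi\big\|\longrightarrow0\qquad(R\to\infty).$$

*Proof.* For $\psi\in\mathcal D$, Duhamel's formula bounds the norm by
$$\sum_\alpha\|Q_\alpha\|\int_0^T\|\Phi(1_{x>R+r}\gamma_\alpha)U(r,-t)\psi\|\,dr .$$
By (2) this is at most $C_\psi\sum_\alpha\int_R^\infty(\|1_{x>y}\gamma_\alpha\|+[1_{x>y}\gamma_\alpha])\,dy$, which tends to zero. The general case follows because $\vartheta_R$ is a seminorm bounded by $2\|\cdot\|$. ∎

For an eigenvector $\phi$ of $L$ and $F\in\mathcal K$, the limit
$$\lim_{T\to\infty}e^{iTL}W(F_T)e^{-iTL}\phi\tag{4}$$
exists. Indeed, the derivative is bounded by $C\sum_\alpha|\langle F_T,\gamma_\alpha\rangle|$, which settles the dense set of $F$ with $[F]<\infty$. Moreover $F\mapsto W(F_T)\phi$ is continuous uniformly in $T$.

Let $e$ be the projection onto the closed span of the vectors (4), the *scattering states*. It commutes with $L$.

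**Lemma 6.** *If $\phi$ is an eigenvector of $L$ and $Y\in B(\mathcal F_{>R})$, then $(1-e)Y_T\phi\to0$ as $T\to\infty$.*

*Proof.* For linear combinations $Y$ of Weyl operators this follows from (4). The projection onto the vacuum of $\mathcal F_{>R+T}$ tends strongly to $1$. Hence $\|Y_T\phi\|\to\|Y\Omega_f\|\,\|\phi\|$ for every $Y$. Since coherent vectors are total in $\mathcal F_{>R}$, the claim extends to all $Y$. ∎

## 3. Return to equilibrium

In this section $\beta<\infty$, and only (I) and (W) are assumed. We often use that a bounded family in $M$ converges strongly once it converges on a separating vector.

### 3.1 Asymptotic fields

Put $G_j(t)=\tau^t(G_j)$. Let $S_h(t,s)\in M$ solve $i\partial_tS_h=h(t)\cdot G(t)\,S_h$ with $S_h(s,s)=1$. It has norm limits as $t,s\to\pm\infty$, and
$$\mathbf S_h(t,s):=S_h(t,s)\,JS_h(t,s)J=e^{itL}U(t,s)e^{-isL}.\tag{5}$$

For $f\in\mathfrak d$ put $h_f(t)=(2\operatorname{Im}\langle g_j,f_t\rangle)_j$. Let $\mathfrak d_1$ be the real subspace on which $h_f$ is a Schwartz function. Let $\mathcal T$ be the space of real functions with Fourier transform in $C_c^\infty(\mathbb R\setminus\{0\})$.

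For $q\in C_c^\infty((0,\infty);\mathbb C^m)$, hypothesis (W) lets us form $f=\sum_j(\Lambda^{-1}q)_jg_j\in\mathfrak d$. It satisfies $h_f(t)=2\operatorname{Im}\int e^{-itu}q(u)\,du$. Therefore
$$\text{every }h\in\mathcal T^m\text{ equals }h_f\text{ for some }f\in\mathfrak d_1.\tag{6}$$
These $f$, together with those pointwise orthogonal to all $g_j(u)$, span a dense subspace for the norm $\|f^\beta\|$. So the $w(f)$ with $f\in\mathfrak d_1$ generate $M_f$.

The Weyl relations give $i\partial_t\tau^t(w(f_t))=h_f(t)\cdot G(t)\,\tau^t(w(f_t))$. For $f\in\mathfrak d_1$ we therefore have the norm limits
$$w_\pm(f):=\lim_{t\to\pm\infty}\tau^t(w(f_t))=S_{h_f}(\pm\infty,0)\,w(f),\qquad S_{h_f}(\infty,-\infty)=w_+(f)w_-(f)^*.\tag{7}$$

By mixing of the free field, $\|\tau^t\tau_f^{-t}(A)\Omega\|\to\|A\Omega_f\|$ for all $A\in M_f$. Together with (7), this shows that $\mu_\pm(A)$ exists for all $A\in M_f$. The map $\mu_\pm$ is a $*$-homomorphism with $\omega\circ\mu_\pm=\omega_f$, hence is normal and injective. It intertwines $\tau_f$ and $\tau$. Put $M_\pm=\mu_\pm(M_f)$.

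We also need asymptotic abelianness:
$$[w(f_t),A]\to0\quad\text{strongly as }|t|\to\infty,\qquad A\in M.\tag{8}$$
For $A=X\otimes w(f')$ this holds in norm, by the Riemann–Lebesgue lemma. To pass to general $A$, let $\Omega_0=1\otimes\Omega_f$. For $A_1\in M$ and $B\in M_f'$,
$$\|[w(f_t),A_1]\Omega_0\|\le(1+\|B\|)\|A_1\Omega_0\|+\|A_1\|\,\|(w(f)-B)\Omega_0\|.$$
Choose $B$ to make the last norm small, and then approximate $A$ by Kaplansky's density theorem. This proves (8).

### 3.2 Incoming and outgoing fields generate everything

**Lemma 7.** *The fixed-point algebra $\mathcal Z$ of $\tau$ is $\mathbb C$, and $\mathcal N:=M_+\vee M_-$ equals $M$.*

*Proof.* By (7) and (8), $\mathcal Z$ commutes with $\mathcal N$.

Replace $f$ by $sf$ in the second identity of (7) and differentiate at $s=0$. By (6), this gives $\int k(t)G_j(t)\,dt\in\mathcal N$ for all $k\in\mathcal T$. Let $Z_j\in\mathcal Z$ be the strong limit of the time averages of $G_j$. Take $\hat k(\lambda)=\chi(\lambda/r)-\chi(r\lambda)$, where $\chi$ is an even cutoff equal to $1$ near zero. These $k$ are bounded in $L^1$. Letting $r\to\infty$ and using the spectral theorem gives
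$$G_j(t)-Z_j\in\mathcal N .$$

It follows that $S_h(\infty,0)=S_h^ZS_h^0$, where $S_h^Z\in\mathcal Z$ is generated by $h(t)\cdot Z$ and $S_h^0\in\mathcal N$. By (7),
$$w(f)Aw(f)^*=(S_{h_f}^Z)^*A\,S_{h_f}^Z\qquad(A\in\mathcal Z).$$
The automorphisms $\operatorname{Ad}w(sf)$ commute with each other. Their derivatives at $s=0$ on $\mathcal Z$ are $i[(\int_0^\infty h_f)\cdot Z,\,\cdot\,]$, and $\int_0^\infty h_f$ ranges over $\mathbb R^m$ by (6). So $[Z_j,Z_l]$ is central in $\mathcal Z$. Then $e^{isZ_j}Z_le^{-isZ_j}=Z_l+is[Z_j,Z_l]$, and boundedness forces $[Z_j,Z_l]=0$. Consequently each $Z_l$ commutes with every $G_j$.

Now let $A\in\mathcal Z$ commute with all $G_j$. It commutes with all $G_j(t)$, hence with $S_h(\infty,0)$, hence by (7) with $M_f$. Thus $A\in M_d$. Then $0=[L,A]=[H_S,A]$, so $A$ is a scalar by (I).

Applied to $Z_l$, this shows that the $Z_l$ are scalars, so $G_j\in\mathcal N$. Every element of $\mathcal Z$ then commutes with the $G_j$, so $\mathcal Z=\mathbb C$.

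Since $G_j(t)\in\mathcal N$, (7) gives $M_f\subset\mathcal N$. Because $M_f$ is a factor, the splitting theorem of Ge and Kadison [GK] says that every von Neumann algebra between $M_f$ and $M_d\otimes M_f$ has the form $\mathfrak B\otimes M_f$. Write $\mathcal N$ in this form. Then $\mathcal N'\cap M=\mathfrak B'\cap M_d$ is finite-dimensional and $\tau$-invariant. On it, $\tau$ is implemented by a Hermitian element of that algebra. This element is $\tau$-fixed, hence scalar. So $\mathfrak B'\cap M_d\subset\mathcal Z=\mathbb C$, and $\mathfrak B=M_d$. ∎

### 3.3 Proof of Theorem 2

By the mean ergodic theorem, $\ker L=\overline{\mathcal Z\Omega}=\mathbb C\Omega$. Let $P$ be the projection onto the singular subspace of $L$, including eigenvectors.

We use the following form of the F. and M. Riesz theorem: a finite complex measure on $\mathbb R$ whose Fourier transform is square integrable on a half-line is absolutely continuous. To obtain it, subtract an $L^2$ density with the same transform on that half-line and divide by $\lambda\pm i$. The result is a finite measure whose transform vanishes on a half-line.

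Let $f\in\mathfrak d_1$ and $\hat k\in C_c^\infty(\mathbb R)$, where $\hat k(\lambda)=\int k(s)e^{-is\lambda}ds$. Define $k_1$ by $\hat k_1(\lambda)=e^{\beta\lambda/2}\hat k(\lambda)$, and put
$$A_t=\int k(s)\,w(f_{s+t})\,ds,\qquad B_t=\int k_1(s)\,Jw(f_{s+t})^*J\,ds .$$
Since $Jw(f)^*\Omega_f=e^{-\beta L_f/2}w(f)\Omega_f$, we have $(A_t-B_t)\Omega_f=0$. By (7) and the rapid decay of $h_f$, $k$ and $k_1$,
$$e^{itL}(A_t-B_t)e^{-itL}=y-y'+O(|t|^{-1})\quad\text{in norm as }t\to\pm\infty,$$
where $y=\mu_\pm(A_0)$ and $y'\in M'$.

Take $\phi=X\otimes w(f')\Omega_f$ with $f'\in\mathfrak d$ bounded. Such vectors are total. We have
$$\|(A_t-B_t)\phi\|=\|X\otimes[A_t,w(f')]\Omega_f\|\le C\int|k(s)|\,|\langle f_{s+t},f'\rangle|\,ds,$$
which is in $L^2(dt)$ by Plancherel's theorem. So for every $\eta\in\mathcal H$, the function $t\mapsto\langle(y-y')^*\eta,e^{itL}\phi\rangle$ is square integrable on a half-line. The corresponding spectral measure is absolutely continuous, whence $\langle(y-y')^*\eta,P\phi\rangle=0$. Thus $yP=y'P$.

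Let $\mathfrak A$ be the unital algebra generated by these $y$, for both signs. It is a $*$-algebra, and $\mathfrak A''=M$ by Lemma 7. Since $y_1y_2P=y_2'y_1'P$, every $y\in\mathfrak A$ has some $y'\in M'$ with $yP=y'P$.

In particular $y\Omega=y'\Omega$, which by Tomita theory gives $\Delta y^*\Omega=y'^*\Omega$. For $\psi\in\operatorname{ran}P\cap D(\Delta)$ we obtain
$$\langle y^*\Omega,\psi\rangle=\langle\Omega,y'\psi\rangle=\langle y^*\Omega,\Delta\psi\rangle .$$
As $\mathfrak A\Omega$ is dense, $\Delta\psi=\psi$. Hence $\operatorname{ran}P=\ker L=\mathbb C\Omega$.

Therefore $e^{itL}\to|\Omega\rangle\langle\Omega|$ weakly. This gives mixing for the states of vectors in $M'\Omega$, and by density for all normal states. By conjugation with $J$, the same holds for $M'$. ∎

## 4. Isothermal erasure

Assume the hypotheses of Theorem 1. Let $K=c\cdot G-\min\operatorname{spec}(c\cdot G)$. Then $K\ge0$, and $\ker K=\mathbb Cv$ for a unit vector $v\in\mathbb C^d$.

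For $b\in\mathbb R$, the operator $L_b=L+b(K-K')$ is the Liouvillean for $H_S+bK$, which also satisfies (I). By Theorem 2 its kernel is spanned by
$$\Omega^b=e^{-\beta(L+bK)/2}\Omega\,/\,\|e^{-\beta(L+bK)/2}\Omega\| .$$
By Araki's perturbation theory [DJP; OP, Ch. 12], $\Omega^b$ is smooth in $b$ and $J\Omega^b=\Omega^b$. Its state $\omega^b$ minimizes $\operatorname{Ent}(\varphi|\omega)+\beta b\,\varphi(K)$ over normal states $\varphi$, where $\operatorname{Ent}\ge0$ is the relative entropy.

Fix $b_1\in\mathcal T$ with $b_1(0)=1$. For $B,\varepsilon>0$ use the drive
$$h(t)=b(\varepsilon t)\,c,\qquad b(\cdot)=B\,b_1(\cdot).$$
This is a slow cycle whose bias at time zero is $B$. Note that $h\in\mathcal T^m$. We need the isothermal theorem on the whole time axis, so we include a proof.

**Lemma 8 (isothermal theorem).** *For fixed $B$,*
$$\delta_\varepsilon:=\sup_{s,t}\|U(t,s)\Omega^{b(\varepsilon s)}-\Omega^{b(\varepsilon t)}\|\longrightarrow0\qquad(\varepsilon\to0).$$

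*Proof.* The function $\xi(r)=\frac d{dr}\Omega^{b(r)}$ is continuous and integrable. Since $L_b\Omega^b=0$, the vector to be estimated is $-\varepsilon\int_s^tU(t,r)\xi(\varepsilon r)\,dr$.

Normalization and $J$-invariance give $\xi(r)\perp\Omega^{b(r)}$. Hence $\xi(r)\in\overline{\operatorname{ran}L_{b(r)}}$. Given $\delta>0$, a partition of unity yields a finite sum $\eta(r)=\sum_i\chi_i(r)\eta_i$, with $\chi_i\in C_c^\infty$ and $\eta_i\in D(L)$, such that $\int\|\xi(r)-L_{b(r)}\eta(r)\|\,dr<\delta$. Now
$$\tfrac d{dr}\,U(t,r)\eta(\varepsilon r)=U(t,r)\big(iL_{b(\varepsilon r)}\eta(\varepsilon r)+\varepsilon\eta'(\varepsilon r)\big).$$
Integrating gives $\delta_\varepsilon\le\delta+\varepsilon(2\sup\|\eta\|+\int\|\eta'\|)$. ∎

The next lemma says that at time zero the region $x<R$ is close to a pure state that does not depend on the initial vector.

Let $\pi$ be the projection of $\mathcal E$ onto the unit vector $\mathbf v=|v\rangle\langle v|$, and let $\kappa_\alpha=\langle\mathbf v,Q_\alpha\mathbf v\rangle$. For $r<0$ put $k_\alpha(r)=1_{x<R}(\gamma_\alpha)_{-r}$. By (D$_+$), $k_\alpha\in L^1((-\infty,0);\mathcal K)$. Define
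$$\zeta=-i\sum_\alpha\kappa_\alpha\int_{-\infty}^0k_\alpha(r)\,dr .$$
Let $\Theta_R\in\mathcal H_{<R}$ be $\mathbf v$ tensored with the normalized coherent vector of amplitude $\zeta$. Let $\Pi_R$ be the projection onto $\Theta_R\otimes\mathcal F_{>R}$.

**Lemma 9 (erasure).** *For every $R$ and every $\psi\in\mathcal H$,*
$$\lim_{B\to\infty}\ \limsup_{\varepsilon\to0}\ \limsup_{t\to\infty}\ \|(1-\Pi_R)U(0,-t)\psi\|=0 .$$

*Proof.* Call a quantity *negligible* if this iterated limit of its norm is zero. By density we may take a unit vector $\psi\in\mathcal D$. Put $\phi(r)=U(r,-t)\psi$.

*The small system.* The variational principle gives
$$\omega^B(K)\le\varphi(K)+\frac{\operatorname{Ent}(\varphi|\omega)}{\beta B}.$$
States dominated by a multiple of $\omega$ have finite relative entropy, and they are norm dense among normal states. Hence $\omega^B(K)\to0$ as $B\to\infty$.

By (5),
$$\langle\phi(r),K\phi(r)\rangle=\big\langle\psi,\tau^t\big(S_h(r,-t)^*\tau^r(K)S_h(r,-t)\big)\psi\big\rangle .$$
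As $t\to\infty$, $S_h(r,-t)$ converges in norm. By Theorem 2, the expression has the same limit as it has for $\psi=\Omega$. The same is true with $K'$ in place of $K$. Since $1-\pi\le C(K+K')$, Lemma 8 gives
$$\limsup_{t\to\infty}\|(1-\pi)\phi(r)\|\le C\big(\omega^{b(\varepsilon r)}(K)^{1/2}+\delta_\varepsilon\big).\tag{9}$$
In particular $(1-\pi)\phi(0)$ is negligible.

*The field.* The displaced number operator dominates the projection orthogonal to its coherent vacuum. Hence
$$\|(1-\Pi_R)\phi(0)\|\le\|(1-\pi)\phi(0)\|+\|(1_{x<R}\otimes1)\mathsf a\phi(0)-\zeta\otimes\phi(0)\| .$$
Apply (1) between times $-t$ and $0$. The free term has norm $\|(1_{x<R-t}\otimes1)\mathsf a\psi\|\to0$. So, up to $o(1)$ as $t\to\infty$, the last vector equals
$$-i\sum_\alpha\int_{-t}^0k_\alpha(r)\otimes U(0,r)(Q_\alpha-\kappa_\alpha)\phi(r)\,dr .$$
We may replace $k_\alpha$ by some $k\in C_c^1((-\infty,0);\mathcal K)$, with an error that is small uniformly in $B,\varepsilon,t$. By (9) and Fatou's lemma, the contribution of $(Q_\alpha-\kappa_\alpha)(1-\pi)$ is negligible.

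It remains to treat $(Q_\alpha-\kappa_\alpha)\pi$. The matrix $(Q_\alpha-\kappa_\alpha)\mathbf v$ has the form $|z\rangle\langle v|$ or $|v\rangle\langle z|$ with $z\perp v$. So it lies in the range of $K-K'$, while $(K-K')\mathbf v=0$. Hence $(Q_\alpha-\kappa_\alpha)\pi=[K-K',X]$ for some operator $X$ on $\mathcal E$. By (2),
$$\tfrac d{dr}\,U(0,r)X\phi(r)=i\,b(\varepsilon r)\,U(0,r)(Q_\alpha-\kappa_\alpha)\pi\phi(r)+O(1),$$
uniformly in $B,\varepsilon,t,r$. Multiply by $k(r)/b(\varepsilon r)$ and integrate by parts. As $\varepsilon\to0$, $b(\varepsilon r)\to B$ in $C^1$ on the support of $k$. So this contribution is $O(1/B)$ in the limit, and is negligible. ∎

### Proof of Theorem 1

By Section 3.1 it remains to show $M_+=M$.

The algebra $M_+$ is invariant under the modular group. By Takesaki's theorem [T], there is an $\omega$-preserving conditional expectation $E:M\to M_+$. The projection onto $\overline{M_+\Omega}$ maps $A\Omega$ to $E(A)\Omega$ and commutes with $J$.

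This projection equals $e$. Indeed, $\Omega$ is the only eigenvector of $L$. The vectors $F=f^\beta-\mathsf jf'^\beta$ are dense in $\mathcal K$, because the matrix $\begin{pmatrix}\sqrt{1+n}&\sqrt n\\ \sqrt n&\sqrt{1+n}\end{pmatrix}$ has determinant $1$. For such $F$ the limit (4) is $\mu_+(w(f))\,J\mu_+(w(f'))\Omega\in\overline{M_+\Omega}$. Taking $f'=0$ gives the reverse inclusion.

Suppose $M_+\ne M$. Then there is $A\in M$ with $E(A)=0$ such that $\psi=A\Omega$ is a unit vector. Let $\delta=1/10$.

By Lemma 5, choose $R$ with $\vartheta_R(\psi),\vartheta_R(\Omega)\le\delta$. This choice does not depend on the drive. By Lemmas 8 and 9, choose $B$ and then $\varepsilon$ such that $(1+\|A\|)\delta_\varepsilon\le\delta$ and, for all large $t$,
$$\|(1-\Pi_R)U(0,-t)\psi\|\le\delta,\qquad\|(1-\Pi_R)U(0,-t)\Omega\|\le\delta.\tag{10}$$
Write $S=S_h(\infty,-\infty)$ and $\mathbf S=SJSJ$. We estimate both components of the unit vector $\mathbf Se^{-itL}\psi$.

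*Reversibility makes its scattering component small.* Lemma 8 and (5) give $\|\mathbf S\Omega-\Omega\|\le\delta_\varepsilon$. Since $JSJ\in M'$,
$$\mathbf Se^{-itL}\psi=S\tau^{-t}(A)S^*\,\mathbf S\Omega,$$
and this is within $\delta$ of $S\tau^{-t}(A)S^*\Omega$.

By (6) and (7), $S=w_+w_-^*$ with $w_\pm=w_\pm(f)$ for some $f\in\mathfrak d_1$. Now $w_--\tau^{-t}(w(f_{-t}))\to0$ in norm as $t\to\infty$. So (8) shows that $w_-^*\tau^{-t}(A)w_--\tau^{-t}(A)$ tends to zero on $\Omega$, hence strongly. Thus
$$S\tau^{-t}(A)S^*\Omega=w_+\tau^{-t}(A)w_+^*\Omega+o(1).$$
The vector $w_+\tau^{-t}(A)w_+^*\Omega$ is annihilated by $e$, because $E$ is an $M_+$-bimodule map that commutes with $\tau$. Therefore
$$\limsup_{t\to\infty}\|e\,\mathbf Se^{-itL}\psi\|\le\delta.\tag{11}$$

*Erasure makes its other component small.* Fix a large $t$. By (10), the vectors $U(0,-t)\psi$ and $U(0,-t)\Omega$ are each within $2\delta$ of a unit vector in $\Theta_R\otimes\mathcal F_{>R}$. So there is a unitary $Y$ on $\mathcal F_{>R}$ with
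$$\|U(0,-t)\psi-YU(0,-t)\Omega\|\le4\delta .$$
Apply $U^R(T)$ and use (3) and the choice of $R$. For all $T\ge0$,
$$\|U(T,-t)\psi-Y_TU(T,-t)\Omega\|\le6\delta .$$
For large $t$ and $T$, Lemma 8 gives $\|U(T,-t)\Omega-\Omega\|\le2\delta$. So $U(T,-t)\psi$ is within $8\delta$ of $Y_T\Omega$.

Apply $(1-e)e^{iTL}$ and let $T\to\infty$. By Lemma 6 and (5), $\|(1-e)\mathbf S_h(\infty,-t)e^{-itL}\psi\|\le8\delta$. Since $\mathbf S_h(\infty,-t)\to\mathbf S$ in norm,
$$\limsup_{t\to\infty}\|(1-e)\,\mathbf Se^{-itL}\psi\|\le8\delta.\tag{12}$$

Inequalities (11) and (12) give $1\le9\delta$, a contradiction. ∎

## 5. Zero temperature: proof of Theorem 3

Here conservation of energy takes the place of erasure.

The limit defining $\mathcal W_+$ exists by (4). It is an isometry because $W(f_t)\to e^{-\|f\|^2/2}$ weakly. Identify $\mathbb C^d\otimes\Gamma(\mathfrak h)$ with the subspace of $\mathcal H$ that has no bosons of negative energy. The eigenvectors of $L$ are then those of $H$, and
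$$\operatorname{ran}e=\operatorname{ran}\mathcal W_+\otimes\Gamma(L^2(\mathbb R_-;\mathfrak k)).$$
So it suffices to prove $e\psi=\psi$ for unit vectors $\psi\in\mathcal D\cap D(H)$. Put
$$\psi_t=e^{-itL}\psi,\qquad\rho_T=\frac1T\int_0^T|\psi_t\rangle\langle\psi_t|\,dt .$$

**Step 1: $\langle\psi_t,N\psi_t\rangle=o(t)$.** Let $\chi\in C_c^\infty(\mathbb R)$ be real and equal to $1$ on $[-1,1]$. On $\Gamma(\mathfrak h)$, for $\nu>0$,
$$N\le d\Gamma(\chi(u/\nu)^2)+\nu^{-1}d\Gamma(u).$$
The expectation of $d\Gamma(u)$ is bounded in time, since $d\Gamma(u)\le C(H+C)$. By (1) and Young's inequality,
$$\|(\chi(u/\nu)\otimes1)\mathsf a\psi_t\|\le C_\psi+C\sqrt t\,\sum_\alpha\|\chi(u/\nu)\gamma_\alpha\|_{L^1(dx)} .$$
Each $\gamma_\alpha$ is in $L^1(dx)$, and its Fourier transform vanishes for $u<0$. By continuity, $\int\gamma_\alpha\,dx=0$. Hence $\|\chi(u/\nu)\gamma_\alpha\|_{L^1}\to0$ as $\nu\to0$, which proves the claim.

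**Step 2: on average, distant intervals are almost empty.** Let $I=(R',R)$ with $0<R'<R$, and put $N_I=d\Gamma(1_I)$. Use (1) between times $t$ and $T$, and apply $1_{I+T-t}\otimes1$. This gives
$$\|N_I^{1/2}\psi_t\|\le\|N_{I+T-t}^{1/2}\psi_T\|+\eta(R'),\qquad\eta(R')=\sum_\alpha\|Q_\alpha\|\int_{R'}^\infty\|1_{x>y}\gamma_\alpha\|\,dy .$$
Since $\int_0^TN_{I+s}\,ds\le|I|\,N$, Step 1 yields
$$\limsup_{T\to\infty}\operatorname{tr}(\rho_TN_I)\le2\eta(R')^2.\tag{13}$$
This bound does not depend on $R$, and it tends to zero as $R'\to\infty$.

**Step 3: a limiting density matrix.** For a projection $p\le1_{x<R}$ on $\mathcal K$, (1) gives
$$\limsup_{t\to\infty}\|d\Gamma(p)^{1/2}\psi_t\|\le C\sum_\alpha\int_0^\infty\|p(\gamma_\alpha)_r\|\,dr .$$
The right side is finite for $p=1_{x<R}$. By dominated convergence it tends to zero for $p=1_{x<R}-q$, as finite-rank projections $q$ increase to $1_{x<R}$.

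On $\mathcal H_{<R}$ the projection $1_{N\le k}\Gamma(q)$ has finite rank, and its complement is at most $N/k+d\Gamma(1_{x<R}-q)$. So the reduced density matrices of $\rho_T$ on $\mathcal H_{<R}$ are asymptotically concentrated, to any accuracy, on finite-dimensional subspaces. By a diagonal argument there are $T_k\to\infty$ along which they converge in trace norm to density matrices $\sigma_R$, for all $R\in\mathbb N$.

Let $V_R:\mathcal H_{<R}\to\mathcal H$ be the isometry that adjoins the vacuum of $\mathcal F_{>R}$. By (13), under $\sigma_R$ the interval $(R',R)$ is occupied with probability at most $2\eta(R')^2$. Hence
$$\|V_R\sigma_RV_R^*-V_{R'}\sigma_{R'}V_{R'}^*\|_1\le C\eta(R').$$
So $V_R\sigma_RV_R^*$ converges to a density matrix $\sigma$ on $\mathcal H$, and
$$\operatorname{tr}(\rho_{T_k}X)\to\operatorname{tr}(\sigma X)\qquad\text{for all }X\in\bigcup_RB(\mathcal H_{<R}).\tag{14}$$

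**Step 4: $\sigma$ is a mixture of eigenvectors.** Let $X\in B(\mathcal H_{<R_0})$ with $\|X\|\le1$, and let $s>0$ and $R\ge R_0$. By (3), $X^R=U^R(s)^*XU^R(s)$ lies in $B(\mathcal H_{<R})$. By Lemma 5,
$$|\operatorname{tr}\rho_T(X^R-X)|\le2\vartheta_R(\psi)+2s/T .$$
Let $T=T_k\to\infty$, and then $R\to\infty$. Lemma 5 also gives $U^R(s)\to e^{-isL}$ strongly. We obtain $\operatorname{tr}(\sigma e^{isL}Xe^{-isL})=\operatorname{tr}(\sigma X)$.

Such $X$ span a $\sigma$-weakly dense subspace of $B(\mathcal H)$, so $\sigma$ commutes with $e^{isL}$. Its eigenspaces for nonzero eigenvalues are finite-dimensional and invariant. They are therefore spanned by eigenvectors of $L$.

**Step 5: conclusion.** Fix $\delta>0$. Choose finitely many orthonormal eigenvectors $\phi_i$ of $L$ such that the projection $P$ onto their span satisfies $\operatorname{tr}\sigma(1-P)<\delta^2$.

The operators $P_R=V_R^*PV_R\otimes1$ satisfy $0\le P_R\le1$ and converge strongly to $P$. Choose $R$ with
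$$\operatorname{tr}\sigma(1-P_R)<\delta^2,\qquad\vartheta_R(\psi)+\sum_i\vartheta_R(\phi_i)<\delta .$$
By (14) there is a time $t\ge0$ with $\|(1-P_R)\psi_t\|<\delta$.

We can write $P_R\psi_t=\sum_iV_R^*\phi_i\otimes\xi_i$ with $\xi_i\in\mathcal F_{>R}$ and $\|\xi_i\|\le1$. This equals $\sum_iY_i\phi_i$, where $Y_i=|\xi_i\rangle\langle\Omega_f|$ is a contraction on $\mathcal F_{>R}$. By (3) and Lemma 5, for all $T\ge0$,
$$\Big\|e^{-iTL}\psi_t-\sum_i(Y_i)_Te^{-iTL}\phi_i\Big\|\le2\delta .$$
Apply $1-e$ and let $T\to\infty$. Lemma 6 gives $\|(1-e)\psi\|\le2\delta$. Since $\delta$ is arbitrary, $e\psi=\psi$. ∎

## 6. Proof of Proposition 4

Write $\gamma$ for any of the $\gamma_\alpha$.

(a) We have $\|1_{|x|>y}\gamma\|=O(y^{-s})$ and $\|1_{|x|>y}\gamma\|_{L^1}=O(y^{1/2-s})$. Both are integrable at infinity.

(b) Take $\theta=0$. There is $a\in(\frac12,1)$ with $\|\partial^k\gamma(u)\|\le C|u|^{a-k}$ for $0<|u|\le1$ and $k\le3$. Decompose $\gamma$ smoothly into a part supported in $|u|\ge\frac12$ and pieces supported in $|u|\sim2^{-l}$, $l\ge0$. Integrate by parts three times. For $k=0,1$ this gives
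$$\|\partial_x^k\gamma(x)\|\le C\sum_{l\ge0}2^{-l(1+a+k)}(1+2^{-l}|x|)^{-3}\le C(1+|x|)^{-1-a-k}.$$
Thus $\|1_{|x|>y}\gamma\|=O(y^{-1/2-a})$. Also $\int\gamma\,dx=0$.

For $F=1_{\pm x>y}\gamma$ and $y\ge1$, the bounds on the $L^1$ norm and the total variation of $F$ give
$$\|F-F_z\|_{L^1}\le C\min(y^{-a},|z|y^{-1-a})\le C|z|^{1/2}y^{-1/2-a}.$$
Using $\int\gamma_\alpha\,dx=0$, we get
$$[F]\le\sum_\alpha\int\|\gamma_\alpha(z)\|\,\|F-F_z\|_{L^1}\,dz\le Cy^{-1/2-a}.$$
This is integrable because $a>\frac12$.

(c) Each $\gamma(u)$ is a real-analytic function, with polynomially bounded derivatives, multiplied by $e^{-\ell|u|}$. For (D$_\pm$) take $\theta(u)=\mp\frac{2\ell}\pi\chi(u)\,u\log|u|$, with a cutoff $\chi$ equal to $1$ near zero. Near zero,
$$e^{i\theta(u)-\ell|u|}=e^{-\ell u}\exp\Big(\mp\frac{2i\ell}\pi\,u\log(u\pm i0)\Big).$$
This extends boundedly and holomorphically to a half-disc in $\pm\operatorname{Im}u>0$. Away from zero, $e^{i\theta}\gamma$ is smooth and rapidly decreasing with all its derivatives. Deforming the contour near zero and integrating by parts shows that $\gamma(x)$ decays rapidly as $x\to\pm\infty$.

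After subtracting a smooth cutoff with the same value at zero, $e^{i\theta}\gamma$ satisfies the derivative bounds used in (b), with $a=3/4$. So $\gamma(x)=O(|x|^{-7/4})$ on both sides. These two estimates give (D$_\pm$). ∎

## References

[A] W. K. Abou Salem, *Nonequilibrium quantum statistical mechanics and thermodynamics*, arXiv:math-ph/0601047.

[AF] W. K. Abou Salem, J. Fröhlich, Lett. Math. Phys. 72 (2005) 153.

[AE] J. Avron, A. Elgart, Commun. Math. Phys. 203 (1999) 445.

[AW] H. Araki, E. J. Woods, J. Math. Phys. 4 (1963) 637.

[BFS] V. Bach, J. Fröhlich, I. M. Sigal, J. Math. Phys. 41 (2000) 3985.

[DG] J. Dereziński, C. Gérard, Rev. Math. Phys. 11 (1999) 383.

[DGK] W. De Roeck, M. Griesemer, A. Kupiainen, *Asymptotic completeness for the massless spin-boson model*, Adv. Math. 268 (2015) 62; arXiv:1301.2357.

[DJ] J. Dereziński, V. Jakšić, *Return to equilibrium for Pauli–Fierz systems*, Ann. Henri Poincaré 4 (2003) 739.

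[DJP] J. Dereziński, V. Jakšić, C.-A. Pillet, Rev. Math. Phys. 15 (2003) 447.

[DK] W. De Roeck, A. Kupiainen, Ann. Henri Poincaré 14 (2013) 253.

[FGS] J. Fröhlich, M. Griesemer, B. Schlein, Ann. Henri Poincaré 3 (2002) 107.

[FM] J. Fröhlich, M. Merkli, Commun. Math. Phys. 251 (2004) 235.

[FS] J. Faupin, I. M. Sigal, Commun. Math. Phys. 328 (2014) 1199.

[G] C. Gérard, *On the scattering theory of massless Nelson models*, Rev. Math. Phys. 14 (2002) 1165.

[GK] L. Ge, R. Kadison, *On tensor products of von Neumann algebras*, Invent. Math. 123 (1996) 453.

[HS] M. Hübner, H. Spohn, Rev. Math. Phys. 7 (1995) 363.

[JP1] V. Jakšić, C.-A. Pillet, *On a model for quantum friction II, III*, Commun. Math. Phys. 176 (1996) 619; 178 (1996) 627.

[JP2] V. Jakšić, C.-A. Pillet, Acta Math. 181 (1998) 245.

[JP3] V. Jakšić, C.-A. Pillet, *A note on the Landauer principle in quantum statistical mechanics*, J. Math. Phys. 55 (2014) 075210.

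[KM] B. Kümmerer, H. Maassen, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 3 (2000) 161.

[KMS] M. Könenberg, M. Merkli, H. Song, *Ergodicity of the spin-boson model for arbitrary coupling strength*, Commun. Math. Phys. 336 (2015) 261; arXiv:1403.3634.

[MB] H. Maassen, D. Botvich, *A Galton–Watson estimate for Dyson series*, arXiv:2607.03235.

[Mø] J. S. Møller, *Fully coupled Pauli–Fierz systems at zero and positive temperature*, J. Math. Phys. 55 (2014) 075203; arXiv:1210.7500.

[OP] M. Ohya, D. Petz, *Quantum Entropy and Its Use*, Springer, 1993.

[R] D. W. Robinson, Commun. Math. Phys. 31 (1973) 171.

[S] H. Spohn, J. Math. Phys. 38 (1997) 2281.

[T] M. Takesaki, *Conditional expectations in von Neumann algebras*, J. Funct. Anal. 9 (1972) 306.
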